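\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\heading}[1]{\bigskip\centerline{\it #1}\nopagebreak\medskip}

\title[Exact projective rates for the central limit theorem]{Exact forward and backward projective rates\\ for the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be the transition operator of a stationary ergodic Markov chain, $f$ a centered $L^2$ function, and $V_n=I+Q+\dots+Q^{n-1}$. We prove the central limit theorem under the condition $\sum_n n^{-2}\|V_nf\|_2\|V_n^*f\|_2<\infty$. This contains the central limit theorems of Maxwell--Woodroofe and of Kipnis--Varadhan, Gordin--Lif\v sic and Derriennic--Lin, and it solves three problems of Peligrad. The condition is exact: for any two regular rates which make the series diverge, there is a bounded $f$ which obeys these rates, has asymptotically linear variance, and satisfies the central limit theorem under no normalization. In particular, neither boundedness nor linear growth of the variance allows the Maxwell--Woodroofe rate to be weakened. This answers two questions of Voln\'y.
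\end{abstract}

\maketitle

\section{Introduction}

Let $(\xi_i)_{i\in\mathbb Z}$ be a stationary ergodic Markov chain with a standard Borel state space, marginal law $\nu$ and transition operator $Q$. We work on the space of trajectories, with the shift $T$ and the $\sigma$-algebras $\F_t=\sigma(\xi_i:i\le t)$, $\G_t=\sigma(\xi_i:i\ge t)$. The $L^2$ norm is denoted by $\|\cdot\|$. For a real $f\in L^2(\nu)$ with zero mean put
\[
S_n=\sum_{i=1}^nf(\xi_i),\qquad \sigma_n=\|S_n\|,\qquad V_n=\sum_{i=0}^{n-1}Q^i .
\]
The adjoint $Q^*$ is the transition operator of the reversed chain, and
\[
E(S_n\mid\F_0)=(QV_nf)(\xi_0),\qquad E(S_n\mid\G_n)=(V_n^*f)(\xi_n).\tag{1}
\]
We ask which bounds on these two predictions of $S_n$ imply the central limit theorem (CLT).

Using the martingale method of \cite{G}, Gordin and Lif\v sic \cite{GL1} obtained the CLT for $f\in(I-Q)L^2$. Their result has two classical extensions. The first assumes
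\[
f\in(I-Q)^{1/2}L^2\tag{2}
\]
and requires $Q$ to be self-adjoint (Kipnis and Varadhan \cite{KV}) or normal (Gordin and Lif\v sic \cite{GL2}, Derriennic and Lin \cite{DL}). The second, due to Maxwell and Woodroofe \cite{MW}, allows any $Q$ and assumes
\[
\sum_{n=1}^\infty\frac{\|V_nf\|}{n^{3/2}}<\infty.\tag{3}
\]

Peligrad and Utev \cite{PU} showed that, for any given positive $c_n\to0$, the condition
\[
\sum_{n=1}^\infty c_n\frac{\|V_nf\|}{n^{3/2}}<\infty\tag{4}
\]
does not make $S_n/\sqrt n$ tight. Voln\'y \cite{V1,V2} proved that $S_n/\sigma_n$ can have two different limit laws under each of the following: (2) with a non-normal $Q$; (4); and $\|V_nf\|=O(\sqrt n/\log n)$, improved to $o(\sqrt n/\log n)$ in \cite{V2}. In his examples the variance is superlinear. He asked whether the CLT is restored if $\sigma_n^2/n$ converges, and whether it is restored if $f\in L^{2+\delta}$. With linear variance, Klicnarov\'a and Voln\'y \cite{KlV} reached the rate $O(\sqrt{n/\log n})$. Further counterexamples are in Dedecker \cite{De} and Cuny and Lin \cite{CL}.

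Our first theorem answers both questions in the negative. By a \emph{rate} we mean a positive nondecreasing sequence $(r_n)$ such that $r_n/\sqrt n$ is nonincreasing. The letter $\N$ denotes a standard normal variable, independent of all other variables. Mixing is meant in the sense of ergodic theory.

\begin{theorem}
Let $(r_n)$ be a rate with $\sum_n r_n/n^{3/2}=\infty$. There exist a mixing stationary Markov chain and a bounded centered function $f$ such that $\|V_nf\|=O(r_n)$ and
\[
\begin{gathered}
\sigma_n^2/n\to1,\ \text{and for every random variable $w$ with $Ew^2\le1$}\\
\text{some subsequence of $S_n/\sqrt n$ converges in law to $w\N$.}
\end{gathered}\tag{5}
\]
If $\sum_n r_n^2/n^2<\infty$, then $f$ also satisfies {\rm(2)}.
\end{theorem}

By the convergence of types theorem, (5) prevents $S_n$ from having a nondegenerate limit law under any centering and norming. The rate can be chosen so that one function satisfies (2), (4) and $\|V_nf\|=o(\sqrt n/\log n)$ together; see part 6 of Section 2. The bound on $\|E(S_n\mid\F_0)\|$ passes to the natural filtration of $(f(\xi_i))$, which is smaller.

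What does restore the CLT is a bound on the backward prediction.

\begin{theorem}
If
\[
\sum_{n=1}^\infty\frac{\|V_nf\|\,\|V_n^*f\|}{n^2}<\infty,\tag{6}
\]
then $\sigma_n^2/n$ converges to some $\sigma^2\in[0,\infty)$ and $S_n/\sqrt n$ converges in law to $\sigma\N$.
\end{theorem}

Under (3) one has $\|V_n^*f\|\le\sigma_n=O(\sqrt n)$ by \cite{MW}, so (6) holds. For every $Q$, condition (2) is equivalent to
\[
\sum_{n=1}^\infty\frac{\|V_nf\|^2}{n^2}<\infty\tag{7}
\]
(Lemma 8), and for normal $Q$ this is (6). Thus both classical CLTs are cases of Theorem 2. The Cauchy--Schwarz inequality also gives the following form of the second one, free of normality.

\begin{corollary}
The conclusion of Theorem 2 holds for every $f\in(I-Q)^{1/2}L^2\cap(I-Q^*)^{1/2}L^2$, that is, whenever {\rm(7)} holds for both $Q$ and $Q^*$.
\end{corollary}

This answers Problems 2 and 3 of Peligrad \cite{Pe} affirmatively. It also answers her Problem 4, since $\sum_n\|Q^nf\|^2<\infty$ implies (7) by Hardy's inequality. Under these hypotheses she had proved the convergence of $\sigma_n^2/n$ and, for totally ergodic chains, a CLT with the random centering $E(S_n\mid\xi_0,\xi_n)$.

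Condition (6) is exact for every division of the decay between the two factors.

\begin{theorem}
Let $(r_n)$, $(r_n^*)$ be rates with $\sum_n r_nr_n^*/n^2=\infty$. There exist a mixing stationary Markov chain and a bounded centered function $f$ such that $\|V_nf\|=O(r_n)$, $\|V_n^*f\|=O(r_n^*)$, and {\rm(5)} holds.
\end{theorem}

Hence the bounds $\|V_nf\|=O(r_n)$, $\|V_n^*f\|=O(r^*_n)$ imply the CLT if and only if $\sum_n r_nr_n^*/n^2<\infty$. The criterion is the same if one also assumes that $f$ is bounded, the chain is mixing, and $\sigma_n^2/n\to1$.

Two further strengthenings are impossible. The chains in Theorems 1 and 3 cannot be aperiodic and Harris recurrent, because for those chains tightness of $S_n/\sqrt n$ implies the CLT (Chen \cite{Ch}; see also \cite{BRZ}). Also, (6) does not imply the weak invariance principle; we give an example at the end of the paper.

Several ideas are borrowed. The dyadic control of the variance by products of forward and backward predictions is from \cite{Pe}, following \cite{PU}. The joint use of forward and backward martingales goes back to Lyons and Zheng \cite{LZ}, and approximation by martingale arrays in this setting to Wu and Woodroofe \cite{WW}. Our examples use Voln\'y's averages of a noise over dyadic lengths \cite{V1}. As in \cite{KlV}, the variance is handed from one noise to the next.

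\section{Proofs}

Logarithms are to base $2$, and $C$ denotes absolute constants. In parts 1--3 we assume (6) and prove Theorem 2. Parts 4 and 5 prove Theorem 3, and part 6 deduces Theorem 1.

\heading{1. Sums over dyadic blocks.}

Put
\[
a_k=2^{-k/2}\|V_{2^k}f\|,\quad b_k=2^{-k/2}\|V^*_{2^k}f\|,\quad \gamma_k=a_kb_k,\quad v_k=2^{-k}\sigma_{2^k}^2 .
\]

\begin{lemma}
$\sum_k\gamma_k<\infty$.
\end{lemma}

\begin{proof}
Let $x_n=\|V_nf\|$, $y_n=\|V_n^*f\|$, $z_n=x_ny_n$. From $V_{u+v}=V_u+Q^uV_v$ we get $|x_{u+v}-x_u|\le x_v$, and similarly for $y$. Hence
\[
x_uy_v\le4(z_u+z_v+z_{u+v}).
\]
Indeed, this is clear if $x_v\ge x_u/2$ or $y_u\ge y_v/2$; otherwise $x_{u+v}\ge x_u/2$ and $y_{u+v}\ge y_v/2$.

Summing $x_n\le x_u+x_{u+n}$ over $u\le n$ gives $nx_n\le\sum_{u\le2n}x_u$, and the same holds for $y$. Therefore $n^2z_n\le24n\sum_{u\le4n}z_u$. It follows that
\[
\sum_k\gamma_k\le24\sum_k4^{-k}\sum_{u\le2^{k+2}}z_u\le C\sum_uz_u/u^2.\qedhere
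\]
\end{proof}

Let $\mathcal I_k$ be the $\sigma$-algebra of $T^{2^k}$-invariant sets and $q_k=2^{-k}E(S_{2^k}^2\mid\mathcal I_k)$.

\begin{lemma}
We have $|v_{k+1}-v_k|\le\gamma_k$, and $q_k$ converges in $L^1$ to a constant $\sigma^2=\lim v_k$.
\end{lemma}

\begin{proof}
Let $n=2^k$. By the ergodic theorem, $E(S_n^2+S_n^2\circ T^n\mid\mathcal I_{k+1})=2nq_k$. Thus
\[
q_{k+1}-q_k=n^{-1}E\big(S_n\cdot(S_n\circ T^n)\mid\mathcal I_{k+1}\big).
\]
A bounded $\mathcal I_{k+1}$-measurable function $Z$ is, up to null sets, both $\F_n$- and $\G_n$-measurable. Conditioning first on $\F_n$ and then on $\G_n$, we get from (1)
\[
E\big(ZS_n\cdot(S_n\circ T^n)\big)=E\big(Z\,(V_n^*f)(\xi_n)\,(QV_nf)(\xi_n)\big).
\]
So $\|q_{k+1}-q_k\|_1\le\gamma_k$, and $q_k$ converges in $L^1$. As $T^{-1}\mathcal I_k=\mathcal I_k$,
\[
\|q_k\circ T-q_k\|_1\le n^{-1}\|S_n^2\circ T-S_n^2\|_1\le4\|f\|\sqrt{v_k/n}\to0.
\]
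The limit is $T$-invariant, hence constant.
\end{proof}

We multiply $f$ by a constant so that $v_k\le1$ for all $k$. The binary expansion of $n$ then gives $\sigma_n\le C\sqrt n$.

\heading{2. Asymptotics of the sums of squares.}

For $0\le k\le j$ we cut a window of length $2^j$ into blocks of length $2^k$ and put
\[
A_{k,j}=2^{-j}\sum_{i=0}^{2^{j-k}-1}S_{2^k}^2\circ T^{i2^k},\qquad
\Delta(k,j)=\sqrt{1+v_k}-E\sqrt{1+A_{k,j}} .
\]
Since $EA_{k,j}=v_k$, we have $0\le\Delta(k,j)\le1$, and $\Delta(k,j)$ measures how far $A_{k,j}$ is from a constant. Let
\[
D(k,j)=\Delta(k,j)-\Delta(k,j+1)
\]
be the gain from doubling the window. We shall show that the loss from merging $2^G$ blocks into one is controlled by such gains, with a constant independent of $G$. For large $G$, it can then be paid for by $G/2$ doublings of the window.

Let $\rho(x,y)=(x-y)^2/(x+y)^{3/2}$. For $x,y>0$ one has $\sqrt{(x+y)/2}-(\sqrt x+\sqrt y)/2\ge\rho(x,y)/16$. With $m=1+A_{k,j}$ this gives
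\[
E\rho(m,m\circ T^{2^j})\le16\,D(k,j).\tag{8}
\]

Fix an integer $G\ge1$, put $\ell=2^G$, and let $j\ge k+G$. For $1\le i\le2^{j-k}$ define
\[
t_i=(i-1)2^k,\qquad Y_i=2^{-j/2}S_{2^k}\circ T^{t_i}.
\]
Split the indices into consecutive groups $I$ of size $\ell$. Then
\[
m=1+\sum_iY_i^2,\qquad \hat m:=1+A_{k+G,j}=1+\sum_I\Big(\sum_{i\in I}Y_i\Big)^2 .
\]
The numbers $m_I=2^{k+G-j}+\sum_{i\in I}Y_i^2$ add up to $m$. Put
\[
s=m^{-3/2}\sum_Im_I^2\le\sqrt m,\qquad \bar s(k,j)=Es .
\]

\begin{lemma}
$\displaystyle \bar s(k,j)\le C(2/3)^{j-k-G}+C\sum_{i=k+G}^{j-1}(2/3)^{j-i}D(k,i)$.
\end{lemma}

\begin{proof}
We have $\bar s(k,k+G)\le\sqrt2$. Let $m,s$ refer to a window of length $2^{j+1}$, and $m',s'$ and $m'',s''$ to its halves. Then
\[
m=\frac{m'+m''}2,\qquad s=\frac{(m')^{3/2}s'+(m'')^{3/2}s''}{4m^{3/2}} .
\]
If $m',m''\le\frac65m$, then $s\le(s'+s'')/3$. Otherwise $|m'-m''|\ge(m'+m'')/5$, so $s\le\sqrt m\le25\rho(m',m'')$. By (8), $\bar s(k,j+1)\le\frac23\bar s(k,j)+CD(k,j)$.
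\end{proof}

\begin{lemma}
Let $\Theta=D(k,j)+\bar s(k,j)+\ell^2\gamma_k$. Then $E\sqrt m-E\sqrt{\hat m}\le C\Theta$, where $C$ does not depend on $G$.
\end{lemma}

\begin{proof}
Reversing time exchanges $a_k$ and $b_k$ and changes neither side. We may therefore assume $a_k\le b_k$.

\smallskip\noindent\emph{(a) Notation.}
Let $h_i=E(Y_i\mid\F_{t_i})$, which is a function of $\xi_{t_i}$. Put $H_I^2=\sum_{i\in I}h_i^2$ and $H^2=\sum_IH_I^2$. For $i\in I$ let $P_i=\sum_{i'\in I,\,i'<i}Y_{i'}$. Then $\hat m-m=2\sum_iP_iY_i$, and
\[
P_i^2\le\ell\sum_{i'\in I}Y_{i'}^2\qquad(i\in I).\tag{9}
\]
By (1),
\[
EH^2\le a_k^2\le\gamma_k,\qquad \sum_i\|E(P_i\mid\G_{t_i})\|\,\|h_i\|\le\ell\gamma_k.\tag{10}
\]

We compare the window with its two neighbours. Let $m_\pm=m\circ T^{\pm2^j}$. Then $m_-$ is $\F_0$-measurable, $m_+$ is $\G_{2^j}$-measurable, and $m,m_\pm\ge1$. Put
\[
\delta=\rho(m,m_-)+\rho(m,m_+),\qquad\Omega_0=\{m/2\le m_-,m_+\le2m\}.
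\]
By (8), $E\delta\le C\Theta$. Since $\rho(x,y)\ge\sqrt{x+y}/9$ when $x/y\notin[1/2,2]$,
\[
\sqrt m+\sqrt{m_-}+\sqrt{m_+}\le C\delta\quad\text{outside }\Omega_0.\tag{11}
\]

\smallskip\noindent\emph{(b) The forward martingale.}
Write $\tilde EZ=E(\sqrt{m_-}\,Z)$. Let $\chi_i$ be the indicator of $\{\sum_{i'<i}Y_{i'}^2\le2m_-\}$, and put
\[
d_i=\frac{\chi_i(Y_i-h_i)}{\sqrt{m_-}},\quad p_i=\frac{\chi_iP_i}{\sqrt{m_-}},\quad
e_I=\Big(\sum_{i\in I}d_i^2\Big)^{1/2},\quad p_I=\max_{i\in I}|p_i| .
\]
The density $\sqrt{m_-}$ is $\F_0$-measurable. So under $\tilde E$ the $d_i$ are martingale differences for the filtration $(\F_{t_{i+1}})$, and the $p_i$ are predictable.

For $r=2,4$ let $\Psi_r(x)=\min(|x|,|x|^r)$. This function is comparable to the convex function $\int_0^{|x|}\min(1,t^{r-1})\,dt$, which has moderate growth. The inequality of Burkholder, Davis and Gundy \cite{BDG} therefore gives, for any martingale differences $(d_i')$,
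\[
\tilde E\,\Psi_r\Big(\max_n\Big|\sum_{i\le n}d_i'\Big|\Big)\le C\,\tilde E\,\Psi_r\Big(\big(\textstyle\sum_id_i'^2\big)^{1/2}\Big).\tag{12}
\]
We also use $\Psi_4(x)\le x^2$ and $\Psi_4(x+y)\le16(\Psi_4(x)+\Psi_4(y))$.

Let $y_I=(\sum_{i\in I}\chi_iY_i^2/m_-)^{1/2}$, so that $e_I\le y_I+H_I/\sqrt{m_-}$. On $\Omega_0$ we have $\sqrt{m_-}\sum_I\Psi_4(y_I)\le Cs$. Outside $\Omega_0$, consider the group containing the last index with $\chi_i=1$. It contributes at most $\sqrt{m/m_-}$ to $\sum_I\Psi_4(y_I)$. The earlier groups together contribute at most $2$, and the later ones contribute nothing. By (10) and (11),
\[
\tilde E\sum_I\Psi_4(e_I)\le C\Theta .
\]
Next, $p_I$ is at most the maximum modulus of the partial sums of $(d_i)_{i\in I}$, plus $\sqrt\ell H_I/\sqrt{m_-}$. By (12) and (10),
\[
\tilde E\sum_I\Psi_4(p_I)\le C\Theta.\tag{13}
\]

Let $M=\sum_ip_i1_{\{|p_i|\le1\}}d_i$. Then $\tilde EM=0$, and the sum of the squared increments of $M$ is at most $\sum_I\min(p_I,1)^2e_I^2$. The function $x\mapsto\Psi_2(\sqrt x)$ is increasing and subadditive. Also $\Psi_2(\min(x,1)y)\le\Psi_4(\max(x,y))$ for $x,y\ge0$. So (12) yields
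\[
\tilde E\Psi_2(M)\le C\,\tilde E\sum_I\big(\Psi_4(p_I)+\Psi_4(e_I)\big)\le C\Theta.\tag{14}
\]

Define
\[
\Omega_1=\Omega_0\cap\{\max_Ip_I\le1,\ |M|\le1\},\qquad Z_\pm=1_{\Omega_1}\sqrt{m_\pm/m}-1 .
\]
Then $|Z_\pm|\le1$, and $\sqrt{m_\pm}Z_\pm^2\le C\delta$ on $\Omega_1$. By (11), (13) and (14),
\[
E\big[(\sqrt m+\sqrt{m_-}+\sqrt{m_+})1_{\Omega_1^c}\big]\le C\Theta,\qquad E\big[\sqrt{m_\pm}\,Z_\pm^2\big]\le C\Theta.\tag{15}
\]
Since $\tilde EM=0$ and $|Z_-M|\le Z_-^2+\Psi_2(M)$, we obtain
\[
\big|E\big[1_{\Omega_1}m_-M/\sqrt m\big]\big|=|\tilde E(Z_-M)|\le C\Theta.\tag{16}
\]

\smallskip\noindent\emph{(c) The remainder.}
Let $R=\sum_iP_ih_i$. We estimate it by conditioning on the future. Let $\chi_i'$ be the indicator of $\{\sum_{i'\ge i}Y_{i'}^2\le2m_+\}$, and put
\[
h_i'=\chi_i'h_i1_{\{|h_i|\le\ell^{-3/2}\sqrt{m_+}\}},\qquad R'=\sum_iP_ih_i' .
\]
The variable $h_i'/\sqrt{m_+}$ is $\G_{t_i}$-measurable and bounded in modulus by $|h_i|$. Thus (10) gives
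\[
|E(R'/\sqrt{m_+})|\le\ell\gamma_k.\tag{17}
\]
On $\Omega_0$ all $\chi'_i$ equal $1$, so $|h_i-h_i'|\le\ell^{3/2}h_i^2$. By (9),
\[
|R-R'|\le\ell^2\sqrt m\,H^2\quad\text{on }\Omega_0.\tag{18}
\]
We claim that everywhere
\[
|R'|/\sqrt{m_+}\le\sqrt2\,\ell H+\sqrt m\,1_{\Omega_0^c}.\tag{19}
\]
On $\Omega_0$ this follows from (9) and the Cauchy--Schwarz inequality. Outside $\Omega_0$, consider the group containing the first index with $\chi_i'=1$; if there is none, $R'=0$. The same argument bounds the contribution of all later groups to $|R'|$ by $\sqrt2\,\ell H\sqrt{m_+}$. The earlier groups contribute nothing. The group itself contributes at most $\ell\cdot\sqrt{\ell m}\cdot\ell^{-3/2}\sqrt{m_+}=\sqrt{mm_+}$. This proves (19).

Now $1_{\Omega_1}R'/\sqrt m=(1+Z_+)R'/\sqrt{m_+}$, and by (19)
\[
|Z_+R'|/\sqrt{m_+}\le Z_+^2+\ell^2H^2+\sqrt m\,1_{\Omega_0^c}.
\]
With (10), (15), (17) and (18) this gives
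\[
\big|E\big[1_{\Omega_1}R/\sqrt m\big]\big|\le C\Theta.\tag{20}
\]

\smallskip\noindent\emph{(d) Conclusion.}
On $\Omega_1$ all $\chi_i$ equal $1$, so $\hat m-m=2(m_-M+R)$. By (9), $R^2\le\ell^2mH^2$. Hence on $\Omega_1$
\[
\sqrt m-\sqrt{\hat m}\le-\frac{\hat m-m}{2\sqrt m}+\frac{(\hat m-m)^2}{2m^{3/2}}
\le-\frac{m_-M+R}{\sqrt m}+C\sqrt{m_-}\,\Psi_2(M)+4\ell^2H^2 .
\]
Outside $\Omega_1$ we use $\sqrt m-\sqrt{\hat m}\le\sqrt m$. The lemma follows from (10), (14), (15), (16) and (20).
\end{proof}

\begin{lemma}
$\displaystyle\lim_{L\to\infty}\limsup_{k\to\infty}\|A_{k,k+L}-\sigma^2\|_1=0$.
\end{lemma}

\begin{proof}
For $j<k$ set $\Delta(k,j)=\Delta(k,k)$ and $D(k,j)=0$. Let $\bar\gamma_k=\gamma_k+\dots+\gamma_{k+G-1}$. By Lemmas 2--4, for all $j\in\mathbb Z$,
\[
\begin{split}
\Delta(k+G,j)\le\Delta(k,j)&+C\sum_{i\le j}(2/3)^{j-i}D(k,i)\\
&+C\min\{1,(2/3)^{j-k-G}\}+C\ell^2\bar\gamma_k .
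\end{split}\tag{21}
\]
For $j<k+G$ this holds simply because $0\le\Delta\le1$.

We average (21) over $j$. Let $\varphi(t)=1/(1+e^{-t})$, so that $\frac14e^{-|t|}\le\varphi'(t)\le e^{-|t|}$. The weights
\[
\omega_J(j)=\varphi\Big(\frac{j-J}G\Big)-\varphi\Big(\frac{j-1-J}G\Big),\qquad j\in\mathbb Z,
\]
sum to $1$ and are at most $CG^{-1}e^{-|j-J|/G}$. With $\Delta(k,\infty)=\lim_j\Delta(k,j)$, put
\[
\Pi(k,J)=\sum_j\omega_J(j)\Delta(k,j)=\Delta(k,\infty)+\sum_i\varphi\Big(\frac{i-J}G\Big)D(k,i).
\]
Let $\Sigma=\sum_ie^{-|i-J|/G}D(k,i)$. For $G\ge10$ we have $\frac23e^{1/G}<\frac34$, and (21) gives
\[
\Pi(k+G,J)\le\Pi(k,J)+\frac CG\Sigma+Ce^{-(J-k)/G}+C\ell^2\bar\gamma_k .
\]
On the other hand, the second expression for $\Pi$ gives
\[
\Pi(k,J-G/2)-\Pi(k,J)\ge\Sigma/16 .
\]
We now fix an even $G\ge10$ with $C/G\le1/16$. Then $\ell$ is an absolute constant, and
\[
\Pi(k+G,J)\le\Pi(k,J-G/2)+Ce^{-(J-k)/G}+C\bar\gamma_k.\tag{22}
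\]

Fix $k_0$ and $L$. Write $k\ge k_0$ as $k=k_1+rG$ with $k_0\le k_1<k_0+G$. Applying (22) $r$ times, we get
\[
\Pi(k,k+L)\le\Pi(k_1,k_1+L+rG/2)+Ce^{-L/G}+C\sum_{i\ge k_0}\gamma_i .
\]
For fixed $k_1$ and $r\to\infty$, the first term on the right tends to $\Delta(k_1,\infty)$. By the ergodic theorem this equals $\sqrt{1+v_{k_1}}-E\sqrt{1+q_{k_1}}$, which tends to $0$ as $k_0\to\infty$ by Lemma 2. Since $\Delta(k,j)$ is nonincreasing in $j$, we also have $\Delta(k,J)\le2\Pi(k,J)$. Using Lemma 1, we conclude that
\[
\limsup_{k\to\infty}\Delta(k,k+L)\le Ce^{-L/G}.
\]
Finally,
\[
E\big(\sqrt{1+A_{k,j}}-\sqrt{1+v_k}\big)^2=2\sqrt{1+v_k}\,\Delta(k,j).
\]
The Cauchy--Schwarz inequality then gives $\|A_{k,j}-v_k\|_1\le C\sqrt{\Delta(k,j)}$.
\end{proof}

\heading{3. Approximation by a martingale array.}

\begin{proof}[Proof of Theorem 2]
Let $k=[\log n]-2L$ and $\epsilon=\|A_{k,k+L}-\sigma^2\|_1$. By Lemmas 1 and 5 we can let $L=L(n)$ tend to infinity so slowly that
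\[
k\to\infty,\qquad\epsilon\to0,\qquad2^L\sqrt{\gamma_k}\to0 .
\]
For each $n$ we may assume $a_k\le b_k$. Otherwise we use the reversed chain for that $n$, which changes neither $\epsilon$ nor the law of $S_n$.

Let $n'$ be the largest multiple of $2^{k+L}$ not exceeding $n$. Then $\|S_n-S_{n'}\|\le C2^{-L/2}\sqrt n$. For $1\le i\le n'2^{-k}$ put now
\[
Y_i=n^{-1/2}S_{2^k}\circ T^{(i-1)2^k},\qquad d_i=Y_i-E(Y_i\mid\F_{(i-1)2^k}).
\]
The sum $\sum_iY_i^2$ consists of $n'2^{-k-L}$ shifted copies of $2^{k+L}A_{k,k+L}/n$, and $2^{k+L}/n\le2^{-L}$. Each $Y_i^2$ is bounded by one of these copies. Hence
\[
\Big\|\sum_iY_i^2-\sigma^2\Big\|_1\le\epsilon+2^{-L},\qquad E\max_iY_i^2\le\epsilon+2^{-L}.
\]
Moreover $\sum_i\|Y_i-d_i\|\le2^{L+1}a_k\le2^{L+1}\sqrt{\gamma_k}$. So the martingale differences $d_i$ satisfy
\[
\Big\|\frac{S_n}{\sqrt n}-\sum_id_i\Big\|\to0,\qquad \Big\|\sum_id_i^2-\sigma^2\Big\|_1\to0,\qquad E\max_id_i^2\to0 .
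\]
The first two relations give $\sigma_n^2/n\to\sigma^2$. By McLeish's theorem \cite[Theorem 2.3]{McL}, the last two imply that $\sum_id_i$ converges in law to $\sigma\N$; the case $\sigma=0$ is immediate.
\end{proof}

\heading{4. Choice of the scales.}

We turn to Theorem 3. The sequences
\[
\alpha_k=2^{-k/2}r_{2^k},\qquad\beta_k=2^{-k/2}r^*_{2^k}
\]
are nonincreasing, the sequences $2^{k/2}\alpha_k$ and $2^{k/2}\beta_k$ are nondecreasing, and $\sum_k\alpha_k\beta_k=\infty$. We may assume, keeping these properties, that
\[
\alpha_k\le\beta_k\le1,\qquad\alpha_k\to0 .
\]
Indeed, $\alpha_k\beta_k\le\min(\alpha_k,\beta_k)(\alpha_k+\beta_k)$. After a time reversal if necessary, we can therefore replace $\alpha_k$ by $\min(\alpha_k,\beta_k)$. If the new sequence has a positive limit $c$, we replace it by $c/(k+3)$. Constant factors are irrelevant.

Let $\Lambda$ be the set of $k\ge0$ such that $2^{k/8}\alpha_k\beta_k\ge2^{i/8}\alpha_i\beta_i$ for all $i\le k$. If $k'$ is the last element of $\Lambda$ not exceeding $k$, then $\alpha_k\beta_k\le2^{-(k-k')/8}\alpha_{k'}\beta_{k'}$. Hence $\sum_{k\in\Lambda}\alpha_k\beta_k=\infty$.

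From now on $\kappa=[\log n]$. We have
\[
\begin{aligned}
\sum_{k\in\Lambda}\alpha_k\min(2^{k/2},n2^{-k/2})&\le C\sqrt n\,\alpha_\kappa,\\
\sum_{k\in\Lambda}\beta_k^2\min(2^k,n^{3/2}2^{-k/2})&\le Cn\beta_\kappa^2 .
\end{aligned}\tag{23}
\]
For the terms with $k>\kappa$ this follows from monotonicity. For the others, let $k'$ be the last element of $\Lambda$ not exceeding $\kappa$. For $k\le k'$, monotonicity and the definition of $\Lambda$ give $\alpha_k\le2^{(k'-k)/8}\alpha_{k'}$ and $\beta_k\le2^{(k'-k)/8}\beta_{k'}$. So these terms add up to at most $C2^{k'/2}\alpha_{k'}\le C2^{\kappa/2}\alpha_\kappa$ and $C2^{k'}\beta_{k'}^2\le C2^\kappa\beta_\kappa^2$, respectively.

\begin{lemma}
For every $K$ and every sufficiently large $K'$ there is a random nondecreasing sequence $(\theta_k)$, with finitely many possible values, such that $\theta_k=0$ for $k\le K$, $\theta_k=\pi/2$ for $k\ge K'$, $\theta_k=\theta_{k-1}$ for $k\notin\Lambda$, and
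\[
\Pr(\theta_k\ne\theta_{k-1})\le\beta_k^2,\qquad\|\theta_k-\theta_{k-1}\|\le2\alpha_k .
\]
\end{lemma}

\begin{proof}
We have $\alpha_k\beta_k\le\alpha_k/\beta_k\le1$. So $\Lambda\cap(K,\infty)$ can be cut into consecutive finite sets $J_1,J_2,\dots$ with $1\le\sum_{k\in J_i}\alpha_k/\beta_k\le2$. Let $p_i=\min_{k\in J_i}\beta_k^2$. Then $\sum_{k\in J_{i+1}}\alpha_k\beta_k\le2p_i$, so $\sum_ip_i=\infty$.

We can therefore choose at random one of finitely many sets $J_i$, each with probability at most $p_i$. Let $\theta$ rise from $0$ to $\pi/2$ on the chosen set, with increments proportional to $\alpha_k/\beta_k$. These increments are at most $2\alpha_k/\beta_k$.
\end{proof}

Choose random variables $w_1,w_2,\dots$, each with finitely many values and $Ew_l^2=1$, such that every $w$ with $Ew^2\le1$ is the limit in law of a subsequence. This is possible because a missing part of the second moment can be placed on a distant atom of small mass.

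Choose positive integers $K_l$ such that
\[
K_{l+1}\ge K_l+l,\qquad2^{-K_l/2}\|w_l\|_\infty\le2^{-l},
\]
and such that Lemma 6 provides a sequence $\theta^{(l)}$ for $K=K_l$, $K'=K_{l+1}$. Take these sequences independent and put
\[
u^{(l)}_k=\sin\theta_k^{(l)}\cos\theta_k^{(l+1)} .
\]
The sequence $u^{(l)}$ vanishes up to $k=K_l$, rises to $1$ at $k=K_{l+1}$, and falls back to $0$ at $k=K_{l+2}$. Moreover,
\[
\sum_l\|u_k^{(l)}\|^2=1\qquad(k\ge K_2).\tag{24}
\]

Let $\phi_l(n)$ and $\psi_l(n)$ be the two sums in (23), restricted to $K_l<k\le K_{l+2}$. They are positive. Each $k$ occurs for at most two values of $l$, so
\[
\sum_l\phi_l(n)\le C\sqrt n\,\alpha_\kappa,\qquad\sum_l\psi_l(n)\le Cn\beta_\kappa^2.\tag{25}
\]

\heading{5. Existence of the chain.}

\begin{lemma}
For every $l$ there are a stationary, irreducible, aperiodic chain $(\xi_t^{(l)})$ on a finite set and a centered function $f_l$ with $|f_l|\le2^{1-l}$, whose partial sums $S_n^{(l)}$ satisfy, for all $n$,
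\begin{align*}
\|E(S_n^{(l)}\mid\xi^{(l)}_0)\|&\le C\phi_l(n),\tag{26}\\
\|E(S_n^{(l)}\mid\xi^{(l)}_n)\|^2&\le C\big(\phi_l(n)^2+\psi_l(n)\big),\tag{27}\\
\big|\,\|S_n^{(l)}\|-\sqrt n\,\|u^{(l)}_\kappa\|\,\big|&\le C\phi_l(n).\tag{28}
\end{align*}
Moreover, for $n_l=2^{K_{l+1}}$, the Wasserstein distance between the laws of $S^{(l)}_{n_l}/\sqrt{n_l}$ and $w_l\N$ tends to $0$ as $l\to\infty$.
\end{lemma}

\begin{proof}
Write $K=K_l$, $K'=K_{l+2}$, $u=u^{(l)}$, $w=w_l$ and $\delta_k=u_k-u_{k-1}$. Call $k$ \emph{active} if $\delta_k\ne0$. Active indices lie in $\Lambda\cap(K,K']$, and
\[
\sum_k\delta_k=0,\quad\sum_k|\delta_k|=2,\quad\|\delta_k\|\le2\alpha_k,\quad\Pr(\delta_k\ne0)\le\beta_k^2 .
\]
We first construct a chain $(\zeta_t)$ with all the required properties except irreducibility and aperiodicity. We then perturb it.

\smallskip\noindent\emph{(a) The chain $(\zeta_t)$.}
Let $\tau$ be uniform on $\mathbb Z/2^{K'}\mathbb Z$, and let $(\varepsilon_t)_{t\in\mathbb Z}$ be independent symmetric signs. Take $u,w,\tau,(\varepsilon_t)$ independent. For $k\le K'$, call $t$ a \emph{$k$-point} if $2^k$ divides $t+\tau$, and let $\lambda_k(t)$ be the last $k$-point strictly before $t$. Let $W(s,t]$ be the sum of $2^{K/2}\varepsilon_i$ over the $K$-points $i\in(s,t]$. For $K<k\le K'$ put
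\[
Z_k(t)=W(\lambda_k(t)-2^k,\lambda_k(t)],\qquad Z_k'(t)=W(\lambda_k(t),t].
\]
These are the sum over the previous block and the running sum over the present block. Define
\[
\zeta_t=\big(u,\ w,\ t+\tau,\ (Z_k(t),Z'_k(t))_{k\text{ active}}\big),\qquad
f_l(\zeta_t)=w\sum_k\delta_k2^{-k}Z_k(t).
\]
The state $\zeta_{t+1}$ is a function of $\zeta_t$ and $\varepsilon_{t+1}$, so $(\zeta_t)$ is a stationary Markov chain. Its state space is the finite support of the law $\nu_l$ of $\zeta_0$. Since $|Z_k|\le2^{k-K/2}$, we have $|f_l|\le2^{1-l}$.

Let $\Gamma_k(t)=Z'_k(t)+\big(1-2^{-k}(t-\lambda_k(t))\big)Z_k(t)$. Then $\|Z_k(t)\|=2^{k/2}$ and $\|\Gamma_k(t)\|\le2\cdot2^{k/2}$. Checking separately the cases where $t-1$ is and is not a $k$-point, we find
\[
2^{-k}Z_k(t)=W(t-1,t]+\Gamma_k(t-1)-\Gamma_k(t).\tag{29}
\]
Put $g(\zeta_t)=w\sum_k\delta_k\Gamma_k(t)$. As $\sum_k\delta_k=0$, we get
\[
f_l(\zeta_t)=g(\zeta_{t-1})-g(\zeta_t),\qquad \|g\|\le C\phi_l(n)\ \text{ for }n\ge2^{K'}.\tag{30}
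\]
In particular $f_l$ is centered.

Now sum $f_l(\zeta_t)$ over $1\le t\le n$. Use (29) for $k\le\kappa$, and the triangle inequality for $k>\kappa$. This gives
\[
\big\|S_n^{(l)}-wu_\kappa W(0,n]\big\|\le C\phi_l(n).\tag{31}
\]
The term $wu_\kappa W(0,n]$ has norm $\sqrt n\|u_\kappa\|$ and conditional mean zero given $\zeta_0$. This proves (26) and (28).

For $n=n_l$ we have $u_\kappa=1$, and $W(0,n]/\sqrt n$ is a normalized sum of $2^{K_{l+1}-K_l}$ independent signs, independent of $w$. The last assertion of the lemma follows from (31), (25) and $\alpha_k\to0$.

\smallskip\noindent\emph{(b) The backward prediction.}
Condition on $u$ and $w$, and suppose $u_\kappa\ne0$. Then $n\ge2^K$, and there are a largest active $p\le\kappa$ and a smallest active $q>\kappa$. We claim that
\[
\|E(W(0,n]\mid\zeta_n)\|^2\le C\big(2^p+n^{3/2}2^{-q/2}\big).\tag{32}
\]

Let $x=\lambda_q(n)$ and $y=\lambda_p(n)-2^p$. Then $n-x$ is uniform on $\{1,\dots,2^q\}$, and $n-y\le2^{p+1}\le2n$. Given $\tau$, the second moment of $W(0,n]$ is at most $2n$. So the event $\{n-x<4\sqrt{n2^q}\}$ contributes at most $8n^{3/2}2^{-q/2}$ to the left side of (32).

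Fix a value of $\tau$ outside this event. Then $x<\min(0,y)$ and $y-x\ge2\sqrt{n2^q}$. The state $\zeta_n$ is measurable for the $\sigma$-algebra $\mathcal H$ generated by $W(x,y]$ and the signs outside $(x,y]$. Indeed, the sums with $k\le p$ involve only times after $y$, and each sum with $k\ge q$ contains all of $(x,y]$ or none of it.

The part $W(\max(0,y),n]$ of $W(0,n]$ has second moment at most $2^{p+1}$. If $y>0$, there remains $W(0,y]$. By exchangeability,
\[
E(W(0,y]\mid\mathcal H)=\frac{N_1}{N_2}W(x,y],
\]
where $N_1$ and $N_2$ count the $K$-points in $(0,y]$ and $(x,y]$. The second moment of this variable is
\[
2^KN_1^2/N_2\le(2n)^2/(y-x)\le2n^{3/2}2^{-q/2}.
\]
This proves (32).

The right side of (32) is at most $C\sum_{k\text{ active}}\min(2^k,n^{3/2}2^{-k/2})$. Averaging over $u$ and $w$, we obtain $\|E(wu_\kappa W(0,n]\mid\zeta_n)\|^2\le C\psi_l(n)$. With (31) this gives (27).

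\smallskip\noindent\emph{(c) The perturbation.}
Let $B$ be the set of states in which all the recorded sums $Z_k,Z'_k$ vanish. Note that $g=0$ on $B$. Fix $\eta\in(0,1)$. A step of $(\xi^{(l)}_t)$ is made as follows. If the present state is in $B$, then with probability $\eta$ it is replaced by a state drawn from $\nu_l(\cdot\mid B)$. After that, a step of $(\zeta_t)$ is made. The law $\nu_l$ remains invariant, and (30) remains true for the new chain.

For fixed $(u,w)$ the chain $(\zeta_t)$ is irreducible, since $\zeta_t$ is a function of $t+\tau$ and of finitely many recent signs. Suppose that $t$ is a $K'$-point and that, in $(t-2^{K'+1},t]$, the two signs used in each block between consecutive $(K+1)$-points are opposite. Then $\zeta_t$ and $\zeta_{t+1}$ both lie in $B$. Thus $B$ contains states with every value of $(u,w)$, and the new chain is irreducible. It is also aperiodic: from the state $\zeta_{t+1}$ just described, it can be replaced by $\zeta_t$ and return to $\zeta_{t+1}$ in one step.

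For $n\ge2^{K'}$ we have $u_\kappa=0$, and (26)--(28) follow from $\|S_n^{(l)}\|\le2\|g\|\le C\phi_l(n)$. Only finitely many $n$ remain, $n_l$ among them. For these, the law of $(\xi^{(l)}_0,\dots,\xi^{(l)}_n)$ is continuous in $\eta$ at $0$. So for small $\eta$ the estimates persist with $2C$ in place of $C$, and the Wasserstein distance changes by at most $1/l$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Take the chains of Lemma 7 independent, and let
\[
\xi_t=(\xi^{(l)}_t)_{l\ge1},\qquad f(\xi_t)=\sum_lf_l(\xi_t^{(l)}).
\]
This is a stationary Markov chain. It is mixing, being a product of mixing chains, and $|f|\le2$. The components are independent and centered, so their squared norms add. By (25)--(27) and $\alpha_\kappa\le\beta_\kappa$,
\[
\|E(S_n\mid\xi_0)\|\le C\sqrt n\,\alpha_\kappa=O(r_n),\qquad\|E(S_n\mid\xi_n)\|\le C\sqrt n\,\beta_\kappa=O(r^*_n).
\]
In view of (1) and $V_n=I+QV_{n-1}$, these are the required bounds.

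By (24), (25) and (28), $|\sigma_n-\sqrt n|\le C\sqrt n\,\alpha_\kappa$ for large $n$. Hence $\sigma_n^2/n\to1$.

For $n=n_l$ we have $u^{(i)}_\kappa=0$ whenever $i\ne l$. So (25) and (28) give $\|S_{n_l}-S_{n_l}^{(l)}\|=o(\sqrt{n_l})$. The last assertion of Lemma 7 and the choice of the $w_l$ now yield (5).
\end{proof}

\heading{6. The square root condition and the invariance principle.}

That (2) implies (7) is known \cite[Proposition 4.6]{CCL}. The converse follows from the classical quadratic estimates for accretive operators (cf.\ \cite{McI}). We include both proofs.

\begin{lemma}
For a contraction $Q$ of a Hilbert space $\mathcal H$ and $f\in\mathcal H$, we have $f\in(I-Q)^{1/2}\mathcal H$ if and only if {\rm(7)} holds.
\end{lemma}

\begin{proof}
Complexify $\mathcal H$ and let $U$ be a unitary dilation of $Q$. For $\chi$ in the disc algebra, $\|\chi(Q)y\|\le\|\chi(U)y\|$, and the same holds for the adjoints. The direct implication follows from the spectral theorem for $U$, because $\sum_nn^{-2}|1-z^n|^2/|1-z|$ is bounded on the unit circle.

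Conversely, assume (7). Let $B=I-Q$ and
\[
R_\lambda=(\lambda+B)^{-1}=\sum_{n\ge1}\lambda(1+\lambda)^{-n-1}V_n\qquad(\lambda>0).
\]
The coefficients sum to at most $1$, and the $n$th has integral $O(n^{-2})$ over $(0,1)$. Together with $\|R_\lambda\|\le1/\lambda$, this gives $\int_0^\infty\|R_\lambda f\|^2d\lambda<\infty$.

For $\operatorname{Re}x\ge0$ we have $|\lambda+x|^2\ge\lambda^2+|x|^2$, so $\int_0^\infty\lambda|x|^2|\lambda+x|^{-4}d\lambda\le1$. By the dilation, $\int_0^\infty\lambda\|(BR_\lambda^2)^*y\|^2d\lambda\le\|y\|^2$ for all $y$. Duality and the Cauchy--Schwarz inequality now show that
\[
g_\epsilon=\int_\epsilon^\infty\lambda^{1/2}BR_\lambda^3f\,d\lambda
\]
converges in norm to some $g$ as $\epsilon\to0$.

We have $B^{1/2}g_\epsilon=\chi_\epsilon(Q)f$, where $\chi_\epsilon(1-x)=\int_\epsilon^\infty\lambda^{1/2}x^{3/2}(\lambda+x)^{-3}d\lambda$. These functions are uniformly bounded on the unit disc. With $c=\int_0^\infty t^{1/2}(1+t)^{-3}dt$, they satisfy $|(1-z)(\chi_\epsilon(z)-c)|\le\epsilon$. Hence $\chi_\epsilon(Q)\to cI$ strongly on the closure of $B\mathcal H$. This closure contains $f$, because $f-V_nf/n\in B\mathcal H$ and $\liminf\|V_nf\|/n=0$. Thus $B^{1/2}g=cf$.
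\end{proof}

\begin{proof}[Proof of Theorem 1]
Apply Theorem 3 with $r_n^*=\sqrt n$, and then Lemma 8.
\end{proof}

Here is the rate announced after Theorem 1. Given $c_n\to0$, put
\[
\varrho_n=\frac{\sqrt n}{\ln(8n)},\qquad
\epsilon_i=\Big(\sum_{n\le N_i}\frac{\varrho_n}{n^{3/2}}\Big)^{-1},\qquad
r_n=\sum_i\epsilon_i\min(\varrho_n,\varrho_{N_i}).
\]
As $N_i\to\infty$, both $\epsilon_i$ and $\epsilon_i\sum_nc_nn^{-3/2}\min(\varrho_n,\varrho_{N_i})$ tend to $0$. Choose the $N_i$ so that both are summable in $i$. Then $(r_n)$ is a rate, $r_n=o(\sqrt n/\log n)$, and $\sum_nc_nr_n/n^{3/2}<\infty$. Each $i$ contributes at least $1$ to $\sum_nr_n/n^{3/2}$, so this series diverges.

Finally we show that Theorem 2 has no functional version. Let $N_1<N_2<\dots$ now be rapidly increasing primes. Let the chain be the translation by $(1,1,\dots)$ on $\prod_l\mathbb Z/N_l\mathbb Z$. It is ergodic, and $Q$ is unitary. Write $|x_l|$ for the distance from the $l$th coordinate to $0$, and put
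\[
g_l(x)=\sqrt{N_l}\,\frac{\log(1+|x_l|)}{\log N_l},\qquad f=\sum_l(Qg_l-g_l).
\]
Treating $|x_l|\le2n$ and $|x_l|>2n$ separately, we get
\[
\|Q^ng_l-g_l\|^2\le C\min(n,N_l)/\log^2N_l .
\]
The components are orthogonal and $\|V_nf\|=\|V_n^*f\|=\sigma_n$. So (6) holds, with $\sigma=0$, provided that $\sum_l1/\log N_l<\infty$.

In $N_l$ steps the $l$th coordinate runs through its whole cycle. For large $l$, the $l$th component of $S_t$, $0\le t\le N_l$, therefore oscillates by at least $\sqrt{N_l}/2$. The earlier components are bounded by $\sum_{i<l}\sqrt{N_i}$. The maximum of the later ones has norm at most $CN_l\sum_{i>l}1/\log N_i$. Both quantities are $o(\sqrt{N_l})$ if the primes grow fast enough. Hence $\max_{t\le n}|S_t|/\sqrt n$ does not tend to $0$ in probability.

\begin{thebibliography}{Wu-Wo}

\bibitem[B-R-Z]{BRZ} A. Brown, J. S. Rosenthal and Q. Zhou, \emph{Markov chain CLTs: resolving open problems}, arXiv:2609.07819 (2026).

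\bibitem[B-D-G]{BDG} D. L. Burkholder, B. J. Davis and R. F. Gundy, \emph{Integral inequalities for convex functions of operators on martingales}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., vol.~II (1972), 223--240.

\bibitem[Ch]{Ch} X. Chen, \emph{Limit theorems for functionals of ergodic Markov chains with general state space}, Mem. Amer. Math. Soc. 139 (1999).

\bibitem[C-C-L]{CCL} G. Cohen, C. Cuny and M. Lin, \emph{On convergence of power series of $L_p$ contractions}, Banach Center Publ. 112 (2017).

\bibitem[C-L]{CL} C. Cuny and M. Lin, \emph{Limit theorems for Markov chains by the symmetrization method}, J. Math. Anal. Appl. 434 (2016).

\bibitem[De]{De} J. Dedecker, \emph{On the optimality of McLeish's conditions for the central limit theorem}, C. R. Math. 353 (2015), 557--561.

\bibitem[D-L]{DL} Y. Derriennic and M. Lin, \emph{Sur le th\'eor\`eme limite central de Kipnis et Varadhan pour les cha\^\i nes r\'eversibles ou normales}, C. R. Acad. Sci. Paris 323 (1996), 1053--1057.

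\bibitem[G]{G} M. I. Gordin, \emph{The central limit theorem for stationary processes}, Soviet Math. Dokl. 10 (1969), 1174--1176.

\bibitem[G-L 1]{GL1} M. I. Gordin and B. A. Lif\v sic, \emph{The central limit theorem for stationary Markov processes}, Soviet Math. Dokl. 19 (1978), 392--394.

\bibitem[G-L 2]{GL2} M. I. Gordin and B. A. Lif\v sic, \emph{A remark about a Markov process with normal transition operator}, Third Vilnius Conference on Probability and Statistics, vol.~1 (1981), 147--148.

\bibitem[K-V]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.

\bibitem[Kl-Vo]{KlV} J. Klicnarov\'a and D. Voln\'y, \emph{On the exactness of the Wu--Woodroofe approximation}, Stochastic Process. Appl. 119 (2009), 2158--2165.

\bibitem[L-Z]{LZ} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

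\bibitem[M-Wo]{MW} M. Maxwell and M. Woodroofe, \emph{Central limit theorems for additive functionals of Markov chains}, Ann. Probab. 28 (2000), 713--724.

\bibitem[McI]{McI} A. McIntosh, \emph{Operators which have an $H_\infty$ functional calculus}, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.

\bibitem[McL]{McL} D. L. McLeish, \emph{Dependent central limit theorems and invariance principles}, Ann. Probab. 2 (1974), 620--628.

\bibitem[Pe]{Pe} M. Peligrad, \emph{On the CLT for additive functionals of Markov chains}, Electron. Commun. Probab. 25 (2020); arXiv:2003.00085.

\bibitem[Pe-U]{PU} M. Peligrad and S. Utev, \emph{A new maximal inequality and invariance principle for stationary sequences}, Ann. Probab. 33 (2005), 798--815.

\bibitem[Vo 1]{V1} D. Voln\'y, \emph{Exactness of martingale approximation and the central limit theorem}, arXiv:0805.1198 (2008).

\bibitem[Vo 2]{V2} D. Voln\'y, \emph{Martingale approximation and optimality of some conditions for the central limit theorem}, J. Theoret. Probab. 23 (2010); arXiv:0912.2864.

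\bibitem[Wu-Wo]{WW} W. B. Wu and M. Woodroofe, \emph{Martingale approximations for sums of stationary processes}, Ann. Probab. 32 (2004), 1674--1690.

\end{thebibliography}

\end{document}
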